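\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Einstein metrics collapsing along non-flat fibers]{A priori estimates for Einstein metrics collapsing along non-flat fibers}
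\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior estimate for Einstein manifolds that look near each point, at some scale, like the product of $\R^k$ with a $K3$ surface from a fixed compact family. The estimate bounds the failure of the fibers to be parallel, independently of their size. The curvature is unbounded in this setting, and we make no assumption on the holonomy of the total space or on the large-scale geometry of the base. It follows that a complete manifold of this kind is Ricci-flat and locally a product. It also follows that $k$-dimensional collapsed limits are smooth outside a set of codimension four, and solve the Einstein equation coupled to a harmonic map into the moduli space of the fiber. The same results hold for fibers near any given closed simply connected manifold with a parallel spinor.
\end{abstract}

\maketitle

\section{Introduction}

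This paper concerns Einstein manifolds that are close to a space of lower dimension. A basic problem is to decide how regular such collapsed limits are, and which equation they inherit. For noncollapsed limits the answer is known: they are smooth and Einstein outside a set of codimension four \cite{CN}. For collapsed limits there is a good theory when the fibers are infranilmanifolds and the curvature stays bounded \cite{CFG,NT,NZ}. If the fibers are instead small copies of a non-flat Ricci-flat manifold, such as a $K3$ surface, then the curvature blows up along every fiber, and passing to a covering space does not help. As far as we know, a priori estimates in this case have only been available for K\"ahler metrics on holomorphic fibrations, where the Einstein condition reduces to a scalar equation. Here we solve the problem for arbitrary Einstein metrics collapsing along smooth $K3$ fibers. We also treat all other fibers of special holonomy, provided that either their shape varies little or the base is close to Euclidean at all scales.

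\subsection{An interior estimate and a splitting theorem}

Let $Y$ be a closed simply connected spin manifold of dimension $d>0$. Let $\cR$ be the set of metrics on $Y$ with a nonzero parallel spinor. These metrics are Ricci-flat. They are the Calabi-Yau, hyperk\"ahler, $G_2$ and $\mathrm{Spin}(7)$ metrics and their products. Fix a set $\cK\subset\cR$ of unit volume metrics which is compact in the $C^\infty$ topology. Fix $k\geq 1$ and put $n=k+d$. We write $B_R$ for the ball of radius $R$ about $0\in\R^k$, and $g_\gamma=g_{\R^k}+\gamma$.

\begin{definition}
A point $x$ of a Riemannian manifold $(M^n,g)$ is an \emph{$\ve$-neck point at scale $r>0$} if there are $\gamma\in\cK$ and a local diffeomorphism $\Phi:B_{1/\ve}\times Y\to M$ with $x\in\Phi(\{0\}\times Y)$ and
\[
\|r^{-2}\Phi^*g-g_\gamma\|_{C^{\lfloor 1/\ve\rfloor}(g_\gamma)}<\ve .
\]
The neck is \emph{embedded} if $\Phi$ is injective.
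\end{definition}

Both $r$ and $\gamma$ may depend on $x$. For small $\ve$, a neighborhood of the set of $\ve$-neck points has a canonical foliation whose leaves are covered by $Y$ (Section \ref{s:foliation}). We denote by $P$ the orthogonal projection of $TM$ onto the tangent spaces of the leaves. The tensor $\nabla P$ vanishes exactly when the leaves are local Riemannian factors. The definition of a neck only gives $|\nabla P|\leq C\ve/r$, which is of no use as $r\to0$.

The moduli space $\cM=\cR/\mathrm{Diff}(Y)$ is a finite-dimensional orbifold with a scale-invariant $L^2$ metric $G$ (Section \ref{s:moduli}). We call $\cK$ \emph{admissible} if one of the following holds.
\begin{itemize}
\item[(a)] $\cK$ lies in a sufficiently small neighborhood of one metric $\gamma_*\in\cR$. The neighborhood depends only on $\gamma_*$ and $k$, and is chosen in Section \ref{s:estimate}.
\item[(b)] $G$ has nonpositive sectional curvature near the image of $\cK$.
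\end{itemize}
If $Y$ is the $K3$ manifold, then every compact set of unit volume Ricci-flat metrics satisfies (b).

\begin{theorem}\label{t:main}
Let $\cK$ be admissible. There are $\ve,C>0$, depending only on $\cK$ and $k$, with the following property. Suppose that $(M^n,g)$ satisfies $\Ric_g=\lambda g$, and that the ball $B(p,2\rho)$ has compact closure and consists of $\ve$-neck points. Then
\begin{equation}\label{e:main}
\sup_{B(p,\rho)}|\nabla P|\leq C\big(\rho^{-1}+|\lambda|^{1/2}\big).
\end{equation}
\end{theorem}

The hypothesis concerns only balls of radius about $r/\ve$. At larger scales the base may be collapsed or have concentrated curvature, and the sizes of different fibers need not be comparable. Letting $\rho\to\infty$ leads to a gap theorem with no assumption at infinity.

\begin{corollary}\label{c:split}
Let $\cK$ be admissible. There is $\ve=\ve(\cK,k)>0$ such that if every point of a complete connected Einstein manifold $(M^n,g)$ is an $\ve$-neck point, then $g$ is Ricci-flat and the universal cover of $M$ is a Riemannian product $N^k\times Y$.
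\end{corollary}

For instance, a closed Einstein manifold which is locally irreducible, or has $\lambda\neq0$, cannot be very collapsed along $K3$ fibers unless the fibers degenerate somewhere.

\begin{rk}
For Einstein metrics the neck condition can be checked in the Gromov-Hausdorff topology. By \cite{An1,Co}, if $r^2|\lambda|\leq\delta$ and $B(x,r/\delta)$ is $\delta r$-close to a ball of the same radius in $(\R^k\times Y,r^2g_\gamma)$, with $\delta\ll\ve$, then $x$ is an $\ve$-neck point.

Since $\Phi$ need not be injective, Theorem \ref{t:main} and Corollary \ref{c:split} also apply to closed fibers with universal cover $\R^a\times Y$; the flat directions are counted as part of $\R^k$. These directions cannot be split off in general. Indeed, the complete metrics of holonomy $G_2$ in \cite{FHN} are everywhere close, at the scale of their circle fibers, to $\R^6\times S^1$.
\end{rk}

\begin{rk}
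Both terms in \eqref{e:main} are needed. Consider, for large $t$, the Ricci-flat Kasner metric and the Einstein cusp
\[
dt^2+t^{2(1-d)/(1+d)}ds^2+t^{4/(1+d)}\gamma,\qquad dt^2+e^{-2t}(g_{\R^{k-1}}+\gamma).
\]
All points are neck points. In the first case $|\nabla P|$ is a positive multiple of $1/t$, and in the second it is a positive constant.
\end{rk}

\subsection{Regularity of collapsed limits}

Let $V:\cM\to\R^+$ be the volume function, and let $\mathbf{D}$ be the vector field on $\cM$ that generates the dilations $\gamma\mapsto e^t\gamma$. We write $\tau=\tr\nabla d$ for the tension field of a map.

\begin{theorem}\label{t:limit}
Let $\cK$ be admissible. Let $(M_i^n,g_i,p_i)$ satisfy $\Ric_{g_i}=\lambda_ig_i$ with $\lambda_i\to\lambda$. Suppose that $B(p_i,2)$ has compact closure and consists of $\ve_i$-neck points with embedded necks, where $\ve_i\to0$ and the scales tend to zero uniformly. Suppose that these balls converge to $(X,p)$ in the Gromov-Hausdorff sense.

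{\rm (1)} For large $i$, a neighborhood of $B(p_i,1)$ is a $Y$-bundle over a Riemannian $k$-manifold $(N_i,q_i)$, and the projection is a Riemannian submersion up to a factor $1+o(1)$. There are functions $w_i$ on $N_i$ such that $w_i$, $|\nabla w_i|$ and the Ricci curvature of $e^{2w_i}q_i$ are uniformly bounded.

{\rm (2)} Suppose that $B(p,1)\subset X$ has Hausdorff dimension $k$. Then outside a relatively closed set $\Sigma$ of Hausdorff dimension at most $k-4$, it is a smooth manifold with a smooth Riemannian metric $q$, and there is a smooth map $\vp$ from this manifold to $\cM$ such that
\begin{align}
\Ric_q-\nabla^2\log V(\vp)-\vp^*G-\lambda q&=0,\label{e:base}\\
\tau_q(\vp)+d\vp(\nabla\log V(\vp))+2\lambda\mathbf{D}&=0.\label{e:map}
\end{align}
If $k\leq3$, then $\Sigma$ is empty.
\end{theorem}

The map $\vp$ records the limiting shape and relative size of the fibers. Admissibility can be dropped if the base is almost Euclidean at all scales above that of the fibers.

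\begin{theorem}\label{t:reif}
Theorem \ref{t:main} holds for every compact set $\cK\subset\cR$ of unit volume metrics under the following extra hypothesis: for each $x\in B(p,2\rho)$ the neck at $x$ is embedded, and if $r$ is its scale, then $B(x,s)$ is $\ve s$-close to $B_s\subset\R^k$ in the pointed Gromov-Hausdorff sense for all $s\in[r/\ve,\rho]$.
\end{theorem}

None of these results says anything about neighborhoods of singular fibers. We also do not know whether Theorem \ref{t:main} holds for every compact $\cK$ without an extra hypothesis.

\subsection{Previous work}

Collapsed limits under a lower Ricci bound are rectifiable, and whether they are manifolds on a large open set was a central question \cite[\S3]{Na}. Hupp-Naber-Wang \cite{HNW} showed that they need not be, using fibrations by small round spheres. So the conclusion of Theorem \ref{t:limit} does not follow from a lower Ricci bound and the presence of smooth fibers.

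Collapse with bounded curvature is described by Cheeger-Fukaya-Gromov \cite{CFG}. Extensions under Ricci bounds, such as \cite{HKRX,NZ}, concern situations where local covers are noncollapsed, and the fibers are again infranil. The same is true of the regular fibers of Einstein $4$-manifolds \cite{CT}. For torus and nilpotent fibers, equations of the form \eqref{e:base}--\eqref{e:map}, and rigidity theorems obtained from them by Bochner formulas, appear in the work of Lott \cite{Lo1,Lo2} and Naber-Tian \cite{NT}. There the equations come from a local symmetry group. Our fibers have no Killing fields.

For Ricci-flat K\"ahler metrics on holomorphic fibrations, Tosatti \cite{To} showed that the Ricci form of the limit is a Weil-Petersson form; \eqref{e:base} is the Riemannian counterpart of this. Uniform convergence was proved in \cite{TWY}, and higher-order estimates by Hein-Tosatti \cite{HT1,HT2}. Hein \cite{He} proved that a Ricci-flat K\"ahler metric on $\mathbb{C}^m\times Y$ which is uniformly equivalent to a product is a product. These are the closest earlier results, and all of them use the complex Monge-Amp\`ere equation. For $G_2$-structures with coassociative $K3$ fibers, Donaldson \cite{Do} derived an adiabatic limit equation formally. As a formal Kaluza-Klein reduction, the system \eqref{e:base}--\eqref{e:map} is classical.

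\subsection{Overview of the proofs}

The Weitzenb\"ock formula for $\nabla P$ contains the curvature of the fibers, which has size $r^{-2}$ and no sign. We therefore work with the map $\vp:M\to\cM$ that sends a point to the Ricci-flat metric nearest to its leaf, and we argue at two scales.

Suppose first that $r=1$ and that $|\nabla P|\leq m\ll1$ on a large ball. We compare $g$ with a product of a base metric and a fiber metric. The base metric cannot be taken flat, because its curvature may be much larger than $m$. After division by $m$, the difference converges to a solution of the linearized Einstein equation on $\R^k\times Y$, up to a source of product type. Stability of $Y$ and separation of variables show that, modulo gauge and products, this solution is a Ricci-flat deformation of $Y$ depending linearly on the base point. The technique of proving estimates under collapse by blowing up to a Liouville theorem on a cylinder is due to Hein-Tosatti \cite{HT1}. We then expand the Einstein equation one order further. The outcome is that $d\vp$ controls $\nabla P$, and that $\vp$ is harmonic up to an error $o(m^2)$ and a term involving $\lambda$.

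At the much larger scale $1/m$ we apply the Bochner formula to $\vp$, as in the Liouville theorems of Cheng \cite{Ch} and Choi \cite{Choi}. We do this on $M$ and not on the base. Then only the Ricci curvature of $M$ enters, which is why no hypothesis on the base is needed. Moreover, the vertical part of the Hessian of $\vp$ contributes a good term $|d\vp|^4$. This term controls the volume of the fibers, which has no a priori bound.

\subsection{Organization of the paper}

Section \ref{s:prelim} recalls the deformation theory of $Y$ and constructs $P$ and $\vp$. Section \ref{s:fiber} contains the analysis at the scale of the fibers. Theorem \ref{t:main} is proved in Section \ref{s:estimate}, Theorems \ref{t:limit} and \ref{t:reif} in Section \ref{s:limits}, and Corollary \ref{c:split} in Section \ref{s:complete}.

\section{The moduli space and the canonical foliation}\label{s:prelim}

Some maps below lose derivatives. We call a map $F$ between spaces of smooth tensors on compact domains \emph{regular} at $t_0$ if for each $l$ there is $l'$ such that $F$ is a map of class $C^l$ from a $C^{l'}$ neighborhood of $t_0$ to $C^l$. In particular, if $t_i,t_i'\to t_0$ smoothly, then
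\begin{equation}\label{e:taylor}
\|F(t_i')-F(t_i)-DF_{t_i}(t_i'-t_i)\|_{C^l}=O(\|t_i'-t_i\|_{C^{l'}}^2).
\end{equation}

\subsection{Formulas for the Ricci tensor}

We use the conventions of \cite{Be} for $\delta=-\dv$ and for the Lichnerowicz Laplacian $\Delta_L=\nabla^*\nabla+\cdots$, but on functions $\Delta=\dv\nabla$. For any metric $p$, put $\beta(h)=\delta h+\frac12d\tr h$, viewed as a vector field. Then (see \cite[1.174]{Be})
\begin{equation}\label{e:lin}
\begin{gathered}
2D\Ric_p(h)=\Delta_Lh-\Lie_{\beta(h)}p,\\
\beta(\Lie_Xp)=\nabla^*\nabla X-\Ric_p(X),\qquad D\Ric_p(\Lie_Xp)=\Lie_X\Ric_p.
\end{gathered}
\end{equation}

We write $(z,y)$ for points of $\R^k\times Y$. A symmetric $2$-tensor has horizontal, mixed and vertical blocks $h^{HH},h^{HV},h^{VV}$. We call $h$ \emph{split} if $h^{HV}=0$, $h^{HH}$ depends only on $z$, and $h^{VV}$ depends only on $y$. If $p=q+\gamma$ is a product metric, then $\Ric_p$ is split, and $\Delta_L$ preserves the blocks. On each block it is the sum of an operator on the base and an operator on $Y$.

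If $q$ is a metric on the base and $\gamma_z$ is a family of metrics on $Y$, then the metric $\hat g=q+\gamma_z$ satisfies
\begin{align}
\Ric_{\hat g}^{VV}&=\Ric_{\gamma_z}-\tfrac12q^{ab}\big(\nabla_a\nabla_b\gamma-\de_a\gamma\,\gamma^{-1}\de_b\gamma+\tfrac12\tr_\gamma(\de_a\gamma)\,\de_b\gamma\big),\label{e:vv}\\
(\Ric_{\hat g})_{ab}&=(\Ric_q)_{ab}-\nabla_a\nabla_b\log\sqrt{\det\gamma}-\tfrac14\langle\de_a\gamma,\de_b\gamma\rangle_\gamma.\label{e:hh}
\end{align}
Here $\nabla_a\nabla_b$ is the $q$-Hessian in $z$ for fixed $y$. These are the usual submersion formulas \cite[Ch.~9]{Be}.

\subsection{The moduli space}\label{s:moduli}

Let $\gamma\in\cR$. Since $\gamma$ is Ricci-flat and $b_1(Y)=0$, the operator $\nabla^*\nabla$ is positive on $1$-forms, and the isometry group of $\gamma$ is finite. Let $K_\gamma$ be the kernel of $\Delta_L$ on symmetric $2$-tensors, and $\Pi_\gamma$ the $L^2$ projection onto it. Note that $\gamma\in K_\gamma$. The operator $\Delta_L$ commutes with trace and divergence, so the elements of $K_\gamma$ have constant trace and zero divergence. We use the following two theorems, and no other consequence of special holonomy.

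\begin{itemize}
\item \emph{Stability} \cite{Wa,DWW}. We have $\Delta_L\geq0$ on symmetric $2$-tensors.
\item \emph{Integrability} \cite{No,AKWW}, combined with the slice theorems of Ebin and Koiso \cite[Ch.~12]{Be}. There is a smooth family $\gamma^s=\gamma+s+O(|s|^2)$ in $\cR$, parametrized by small $s\in K_\gamma$, with $\delta_\gamma\gamma^s=0$ and $\dim K_{\gamma^s}=\dim K_\gamma$. Every Ricci-flat metric near $\gamma$ is the pullback of some $\gamma^s$ by a diffeomorphism near the identity.
\end{itemize}

These families are the orbifold charts of $\cM$. The tangent space at $\gamma$ is $K_\gamma$, and we set
\[
G(\psi,\psi')=\frac14\fint_Y\langle\psi,\psi'\rangle_\gamma\,dv_\gamma .
\]
The field $\mathbf{D}$ is given by $\gamma\in K_\gamma$. It is a Killing field of constant length orthogonal to the level sets of $V$. Hence $\cM=\R\times\cM_1$ isometrically, where $\cM_1=\{V=1\}$. The function $\log V$ is linear on the first factor, and $d\log V(\mathbf{D})=d/2$.

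On the $K3$ manifold every Ricci-flat metric is hyperk\"ahler \cite{Hi}. The period map is, up to a constant factor, a local isometry from $\cM_1$ to the symmetric space $\mathrm{SO}_0(3,19)/(\mathrm{SO}(3)\times\mathrm{SO}(19))$; see \cite{An2}. This gives condition (b).

For $p=q+\gamma$ with $\gamma\in\cR$ and $q$ arbitrary, integrating \eqref{e:lin} over $Y$ gives
\begin{equation}\label{e:avg}
\begin{aligned}
\Pi_\gamma\big(D\Ric_p(h)^{VV}\big)&=-\tfrac12\Delta_q\big(\Pi_\gamma h^{VV}\big),\\
\fint_YD\Ric_p(h)^{HH}&=D\Ric_q\Big(\fint_Yh^{HH}\Big)-\tfrac12\nabla_q^2\fint_Y\tr_\gamma h^{VV}.
\end{aligned}
\end{equation}
In the first line we used that $\Pi_\gamma$ annihilates Lie derivatives of $\gamma$.

\begin{lemma}\label{l:retract}
For each metric $\gamma'$ close to $\gamma\in\cR$ there is a unique nearby $\hat\gamma=\mathcal{N}(\gamma')\in\cR$ with
\begin{equation}\label{e:orth}
\delta_{\hat\gamma}(\gamma'-\hat\gamma)=0,\qquad\Pi_{\hat\gamma}(\gamma'-\hat\gamma)=0.
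\end{equation}
The map $\mathcal{N}$ is regular at $\gamma$ and commutes with diffeomorphisms and scaling. We have $D\mathcal{N}_\gamma(\psi)=\psi$ for $\psi\in K_\gamma$. If $\gamma_i'\to\gamma$ smoothly, then $\|\gamma_i'-\mathcal{N}(\gamma_i')\|_{C^l}=O(\|\Ric_{\gamma_i'}\|_{C^l})$ for all $l\geq1$.
\end{lemma}

\begin{proof}
For a small vector field $X$ of class $C^{l,\alpha}$, let $f_X=\exp^\gamma X$. Consider
\[
(X,s,\gamma')\mapsto\big(\delta_{\gamma^s}f_X^*\gamma',\ \Pi_\gamma\Pi_{\gamma^s}(f_X^*\gamma'-\gamma^s)\big)\in C^{l-2,\alpha}\times K_\gamma .
\]
This map is as many times differentiable as we wish if $\gamma'$ ranges over $C^{l'}$ with $l'$ large. Its derivative in $(X,s)$ at $(0,0,\gamma)$ is $(\delta\Lie_X\gamma,-s)$, which is invertible because there are no Killing fields. The implicit function theorem gives $\mathcal{N}(\gamma')=(f_X)_*\gamma^s$. It also gives uniqueness, since all nearby elements of $\cR$ have this form. Uniqueness implies equivariance and $\mathcal{N}(\gamma^s)=\gamma^s$, hence the formula for $D\mathcal{N}_\gamma$.

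Let $u=\gamma'-\hat\gamma$. By \eqref{e:lin} and \eqref{e:orth}, $2D\Ric_{\hat\gamma}(u)=\Delta_Lu-\nabla^2\tr u$, and the trace of this tensor is $-2\Delta\tr u$. Since $u\perp K_{\hat\gamma}$, the function $\tr u$ has mean zero. Schauder estimates, first for $\tr u$ and then for $u$, give
\[
\|u\|_{C^{l+1,\alpha}}\leq C\|D\Ric_{\hat\gamma}(u)\|_{C^{l-1,\alpha}}\leq C\|\Ric_{\gamma'}\|_{C^{l}}+C\|u\|_{C^{l+1,\alpha}}^2.
\]
The constant is uniform because $\dim K_{\hat\gamma}$ is constant, and the last term can be absorbed.
\end{proof}

\begin{lemma}\label{l:conn}
Let $\gamma_z$ be a smooth family in $\cR$ with $\de_a\gamma\in K_{\gamma_0}$ at $z=0$ for all $a$. Let $\vp(z)=[\gamma_z]\in\cM$. Then at $z=0$, for any metric $q$ on the base,
\[
\tau_q(\vp)=\Pi_{\gamma_0}\big(q^{ab}(\nabla_a\nabla_b\gamma-\de_a\gamma\,\gamma^{-1}\de_b\gamma)\big).
\]
\end{lemma}

\begin{proof}
Use the chart $\gamma^s$ centered at $\gamma_0$, and denote $s$-derivatives by subscripts. We have $(1-\Pi_{\gamma^s})\gamma^s_{i}=O(|s|)$, so $G_{ij}=\frac14\fint\langle\gamma^s_i,\gamma^s_j\rangle+O(|s|^2)$. The normalized volume measure is stationary at $s=0$, because the traces of the $\gamma^s_i$ are constant there. Also $\tr(\gamma^s_i\gamma^s_j\gamma^s_l)$ is symmetric in $i,j,l$. Hence at $s=0$,
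\[
\Gamma_{ij,l}=\frac14\fint_Y\big(\langle\gamma^s_{ij},\gamma^s_l\rangle-\tr(\gamma^s_i\gamma^s_j\gamma^s_l)\big).
\]
This proves the lemma for families $\gamma^{s(z)}$. In general $\gamma_z=f_z^*\gamma^{s(z)}$, and the hypothesis forces $f_z=\mathrm{id}+O(|z|^2)$. So $f_z$ only adds Lie derivatives of $\gamma_0$ to $\nabla_a\nabla_b\gamma$, and $\Pi_{\gamma_0}$ annihilates these.
\end{proof}

\subsection{The canonical foliation}\label{s:foliation}

We use a notion due to Lagac\'e-Lynch \cite{LL}. A closed submanifold of codimension $k$ has \emph{quasi-parallel mean curvature} (QPMC) if the $k$-th eigenvalue of $\nabla^*\nabla$ on its normal bundle is smaller than the next one, and its mean curvature vector lies in the span of the first $k$ eigensections. They construct QPMC foliations for metrics near $\R^k\times S^d$. The same method applies to $\R^k\times Y$, and we give the argument in the form that we need.

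\begin{lemma}\label{l:fol}
If $g$ is close to $g_\gamma$ on $B_2\times Y$, then the QPMC submanifolds close to the slices $\{z\}\times Y$ foliate a neighborhood of $\overline{B_1}\times Y$. Let $P$ be the orthogonal projection onto their tangent spaces. Then the map $\cT(g)=\nabla^gP$ is regular at $g_\gamma$. If $p$ is a product metric near $g_\gamma$, then $\cT(p)=0$, and $D\cT_p$ annihilates all split tensors and all Lie derivatives $\Lie_Xp$.
\end{lemma}

\begin{proof}
A submanifold close to a slice is the graph of $z+u$, for a unique $z\in\R^k$ and a unique small $u:Y\to\R^k$ of mean zero. Identify its normal bundle with $Y\times\R^k$ by means of $dz$. For a slice of $g_\gamma$, the normal Laplacian has kernel $\R^k$ and a spectral gap. So for nearby $(g,u)$, with $u\in C^{l,\alpha}$ and $l\geq3$, the spectral projection $E$ onto the first $k$ eigensections is defined and close to the averaging operator $E_0$. The operator $1-E_0$ is injective on the range of $1-E$. Hence the QPMC condition for the mean curvature $H$ is
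\[
\mathcal{F}(g,z,u):=(1-E_0)(1-E)H=0.
\]
At $(g_\gamma,z,0)$ we have $H=0$, so $D_u\mathcal{F}=\Delta_\gamma$. This is invertible on functions of mean zero. The implicit function theorem gives a unique small solution $u(g,z)$, which depends regularly on $g$ and smoothly on $z$. The map $(z,y)\mapsto(z+u(g,z)(y),y)$ is close to the identity, so the graphs form a foliation.

For a product metric the slices are totally geodesic, so they are the leaves and $\cT=0$. By uniqueness, $\cT$ also vanishes on pullbacks of products by diffeomorphisms near the identity. Differentiating these two statements gives the last assertion.
\end{proof}

Call vectors tangent to the leaves vertical, and vectors normal to them horizontal. The tensor $\nabla P$ is equivalent to the pair
\[
\II(v,w)=(1-P)\nabla_vw\quad(v,w\text{ vertical}),\qquad S(X,X')=P\nabla_XX'\quad(X,X'\text{ horizontal}),
\]
and $|\nabla P|^2=2|\II|^2+2|S|^2$. For a function $f$ on $\R^k$ and $\psi\in K_\gamma$,
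\begin{equation}\label{e:DT}
D\cT_{g_\gamma}(f\psi)\quad\text{has components}\quad\II=-\tfrac12\psi\otimes\nabla f,\quad S=0.
\end{equation}
Indeed, the slices of $g_\gamma+tf\psi$ have $\II=-\frac t2\psi\otimes\nabla f$ and $S=0$. Their mean curvature is constant to first order in $t$, since $\tr\psi$ is constant. So $\de_t\mathcal{F}=0$ at $t=0$, and the leaves differ from the slices by $O(t^2)$.

\begin{lemma}\label{l:glue}
For small $\ve$, the foliations given by Lemma \ref{l:fol} on the inner halves $B_{1/(2\ve)}\times Y$ of all $\ve$-necks of $M$ descend to one foliation on the union of their images.
\end{lemma}

\begin{proof}
Let $\Phi_1,\Phi_2$ be necks, possibly equal, with scales $r_1\leq r_2$. Suppose that $\Phi_1(w_1)=\Phi_2(w_2)$ for points $w_j=(z_j,y_j)$ in the inner halves. Put $U=B_2(z_1)\times Y$. Every path of length less than $r_2/(4\ve)$ starting at $\Phi_2(w_2)$ lifts through $\Phi_2$. Since $Y$ is compact and simply connected, paths of bounded length in $U$ with the same endpoints are homotopic through paths of bounded length. So for small $\ve$ we have $\Phi_1|_U=\Phi_2\circ F$, where $F$ is a local isometry of the pulled back metrics and $F(w_1)=w_2$.

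Along any sequence with $\ve\to0$ the ratio $r_2/r_1$ is bounded, since otherwise $Y$ would have a flat metric. So $F$ subconverges smoothly to a local homothety between model cylinders. On $U$, and on $\R^k\times Y$, the parallel vector fields of a model metric span exactly the horizontal distribution. Thus the limit maps slices diffeomorphically onto slices. For small $\ve$, therefore, $F$ maps the leaf through $w_1$ onto a QPMC submanifold close to a slice. This must be the leaf through $w_2$.
\end{proof}

This defines $P$. By Lemma \ref{l:fol}, if $x$ is an $\ve$-neck point at scale $r$ and $\Ric_g=\lambda g$, then
\begin{equation}\label{e:crude}
r|\nabla P|\leq C\ve\ \text{ on }B(x,r/(4\ve)),\qquad r^2|\lambda|\leq C\ve.
\end{equation}
The universal cover of the leaf through $x$ is $Y$ with a metric $\gamma'$, well defined up to diffeomorphism. We define the \emph{moduli map} by
\[
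\vp(x)=[\mathcal{N}(\gamma')]\in\cM.
\]
It is constant on the leaves and has smooth local lifts to the charts of $\cM$. All computations with $\vp$ are done on such lifts, and quantities like $|d\vp|^2$ or $\langle\tau(\vp),d\vp\rangle$ do not depend on the lift. Finally, the leaf space of a neck has a \emph{base metric} $q$: we let $q(\xi,\xi)$ be the average over the leaf of the squared length of the horizontal lift of $\xi$.

\section{The Einstein equation at the scale of the fibers}\label{s:fiber}

In this section $\cK$ need not be admissible. The main point of the next proposition is that the errors in (2) and (4) are $o(m_i^2)$, however small $m_i$ is compared with the curvature of the base.

\begin{proposition}\label{p:key}
Let $\Ric_{g_i}=\lambda_ig_i$, and let $x_i\in M_i$ be $\ve_i$-neck points at scales $r_i$, with $\ve_i\to0$. Suppose that $m_i>0$, $m_ir_i\to0$, and that for some $R_i\to\infty$,
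\begin{equation}\label{e:hyp}
|\nabla P_i|+|\lambda_i|^{1/2}\leq m_i\quad\text{on }B(x_i,R_ir_i).
\end{equation}
Then the following hold at $x_i$, with $C=C(\cK,k)$.

{\rm (1)} $|\nabla P_i|\leq C|d\vp_i|+o(m_i)$, and $|d\vp_i|\leq Cm_i$ for large $i$.

{\rm (2)} $|\tau_{g_i}(\vp_i)+2\lambda_i\mathbf{D}|=o(m_i^2)$.

{\rm (3)} The average of $|d\vp_i\circ\II|^2$ over the leaf through $x_i$ is at least $\frac1k|d\vp_i|^4-o(m_i^4)$.

{\rm (4)} The left-hand sides of \eqref{e:base} and \eqref{e:map}, evaluated on $(q_i,\vp_i,\lambda_i)$, have norm $o(m_i^2)$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. The statement is scale invariant, so let $r_i=1$. We pull everything back to the necks and drop the index $i$. Then $m\to0$, and we may assume that $g\to g_\gamma$ smoothly on compact subsets of $\R^k\times Y$ for some $\gamma\in\cK$. Unless stated otherwise, the symbols $O$ and $o$ refer to every $C^l$ norm on every compact set.

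We first change coordinates by diffeomorphisms converging smoothly to the identity. By Lemma \ref{l:fol} we can arrange that the leaves are the slices and that $x\in\{0\}\times Y$. Using horizontal lifts of the rays through $0\in\R^k$, we can also make the curves $t\mapsto(tz,y)$ horizontal. Then
\[
g=Q_{ab}\,dz^adz^b+\gamma_z(dy+A_adz^a,dy+A_bdz^b),\qquad z^aA_a=0,
\]
where the $A_a$ are vertical vector fields. The base metric $q_{ab}(z)$ is the average of $Q_{ab}(z,\cdot)$ with respect to $\gamma_z$. Define
\[
p=q+\gamma_0,\qquad h=(g-p)/m.
\]
Thus $p$ is a product metric converging smoothly to $g_\gamma$.\medskip

\noindent\emph{Claim 1.} For all $R\geq1$ we have $\limsup\|h\|_{C^0(B_R\times Y)}\leq CR$. Moreover, for all $l$,
\[
\limsup\|h\|_{C^l(B_R\times Y)}\leq C_lR\,\limsup\|\nabla P/m\|_{C^l(B_R\times Y)}.
\]

\noindent\emph{Proof of Claim 1.} The horizontal lifts of the coordinate fields are $X_a=\de_a-A_a$. Their brackets with each other and with vertical fields are vertical. Hence, for vertical $v$,
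\begin{equation}\label{e:struct}
\begin{gathered}
\de_a\gamma_z-\Lie_{A_a}\gamma_z=-2\langle\II,X_a\rangle,\qquad[X_a,X_b]=S(X_a,X_b)-S(X_b,X_a),\\
v(Q_{ab})=-\langle S(X_a,X_b)+S(X_b,X_a),v\rangle.
\end{gathered}
\end{equation}
The condition $z^aA_a=0$ gives $z^a[X_a,X_b]=-(z^a\de_aA_b+A_b)$. Integrating along rays,
\begin{equation}\label{e:radial}
\gamma_z-\gamma_0=-2\int_0^1z^a\langle\II,X_a\rangle(tz)\,dt,\qquad A_b(z)=-\int_0^1tz^a[X_a,X_b](tz)\,dt.
\end{equation}
The last identity in \eqref{e:struct} bounds $Q-q$, which has average zero on each leaf. The claim follows from these formulas and \eqref{e:hyp}.\hfill$\Box$\medskip

\noindent\emph{Claim 2.} For all $l$ and $z_0\in\R^k$, we have $\limsup\|\nabla P/m\|_{C^l(B_1(z_0)\times Y)}\leq C_l(1+|z_0|)$.\medskip

\noindent\emph{Proof of Claim 2.} Write $U_j=B_j(z_0)\times Y$. In this proof, ``bounded'' means that the upper limit as $i\to\infty$ is at most $C_l(1+|z_0|)$. The constants in the elliptic estimates below are independent of $z_0$ for large $i$, because $p$ converges to the translation invariant metric $g_\gamma$.

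The tensor $g-p$ is $O(m)$ in $C^0$, and it is $o(1)$ in every $C^l$. By interpolation, $g-p=O(m^{3/4})$ in every $C^l$. Since $|\lambda|\leq m^2$, we also have $\Ric_p=O(m^{3/4})$. Now \eqref{e:taylor} gives
\begin{equation}\label{e:first}
D\Ric_p(h)=-\Ric_p/m+o(1),\qquad\nabla P/m=D\cT_p(h)+o(1).
\end{equation}

Solve $\nabla^*\nabla X-\Ric_p(X)=-\beta(h)$ on $U_4$ with zero boundary values, using the metric $p$. The operator is coercive because $\Ric_p\to0$. So $\|X\|_{W^{1,2}}\leq C\|h\|_{L^2}$ is bounded, and $X=O(m^{-1/4})$ on $U_3$ by interior estimates. Put $h'=h+\Lie_Xp$. This tensor is bounded in $L^2$ and satisfies $\beta(h')=0$. Since $\Lie_X\Ric_p=O(m^{1/2})$, we get from \eqref{e:lin} and \eqref{e:first} that
\[
\Delta_Lh'=-2\Ric_p/m+o(1)\quad\text{on }U_3.
\]

We have no bound on $\Ric_p/m$, but it is split, and so it can be eliminated. Let $\bar c(z)$ be the $\gamma_0$-average of $h'^{HH}$. Averaging commutes with $\Delta_L$, so
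\[
\Delta_L(h'^{HH}-\bar c)=o(1),\qquad\Delta_Lh'^{HV}=o(1).
\]
View $h'^{VV}$ as a function of $z$ with values in tensors on $Y$, and let $d_z$ be its differential in $z$. The vertical part of the source does not depend on $z$. Thus the sum of the Hodge Laplacian of $q$ and the Lichnerowicz Laplacian of $\gamma_0$, applied to $d_zh'^{VV}$, is $o(1)$. Also $d_zh'^{VV}$ is bounded in $W^{-1,2}$. By interior estimates, $h'^{HH}-\bar c$, $h'^{HV}$ and $d_zh'^{VV}$ are bounded in $C^l(U_2)$ for all $l$.

Let $\bar a(y)=h'^{VV}(z_0,y)$. Then $h''=h'-\bar c-\bar a$ is bounded in every $C^l(U_2)$. It differs from $h$ by a split tensor and a Lie derivative of $p$. So $D\cT_p(h)=D\cT_p(h'')$ by Lemma \ref{l:fol}, and \eqref{e:first} proves the claim.\hfill$\Box$\medskip

By Claims 1 and 2, a subsequence of $h$ converges smoothly on compact sets to a tensor $h_\infty$, all of whose derivatives grow at most polynomially. By \eqref{e:first}, the tensor $D\Ric_{g_\gamma}(h_\infty)$ is split, and $\nabla P/m$ converges smoothly to $T=D\cT_{g_\gamma}(h_\infty)$. By \eqref{e:hyp}, $|T|\leq1$ on all of $\R^k\times Y$.\medskip

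\noindent\emph{Claim 3.} There are $\psi_1,\dots,\psi_k\in K_\gamma$ such that $T$ has components $\II=-\frac12\sum_a\psi_a\otimes\de_a$ and $S=0$.\medskip

\noindent\emph{Proof of Claim 3.} Here all operators refer to $g_\gamma$. Write $\beta(h_\infty)=W+W'$, where $W(z)$ is the fiber average of the horizontal part. The fiber operator $\nabla^*\nabla$ is positive on vector fields of $Y$ and on functions of mean zero. Hence $e^{-t\nabla^*\nabla}W'$ decays exponentially in $t$, up to factors polynomial in $t$ and $|z|$. So
\[
X=-\int_0^\infty e^{-t\nabla^*\nabla}W'\,dt
\]
solves $\nabla^*\nabla X=-W'$, and it has polynomial growth together with its derivatives. The tensor $h'=h_\infty+\Lie_Xg_\gamma$ satisfies $\beta(h')=W$. Since $\Lie_Wg_\gamma$ is split, \eqref{e:lin} shows that $\Delta_Lh'$ is split.

Expand the three blocks of $h'$ in eigenfunctions, eigen-$1$-forms and eigentensors of $Y$, respectively. Leave aside the constant eigenfunction in the horizontal block. Every other coefficient $f(z)$ has polynomial growth and solves
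\[
(-\Delta_{\R^k}+\mu)f=\mathrm{const},
\]
where $\mu$ is the eigenvalue and the constant is zero outside the vertical block. By stability and $b_1(Y)=0$, we have $\mu>0$ except for the coefficients along $K_\gamma$. If $\mu>0$, the Fourier transform shows that $f=\mathrm{const}/\mu$. If $\mu=0$, it shows that $f$ is a polynomial. So $h'$ is the sum of a split tensor and a polynomial $F:\R^k\to K_\gamma$.

By Lemma \ref{l:fol} and \eqref{e:DT}, $T$ has components $\II=-\frac12\sum_a\de_aF\otimes\de_a$ and $S=0$. Since $T$ is bounded, the polynomials $\psi_a=\de_aF$ are constant.\hfill$\Box$\medskip

Inserting Claim 3 into \eqref{e:struct} and \eqref{e:radial}, we obtain
\begin{equation}\label{e:exp}
\gamma_z=\gamma_0+mz^a\psi_a+o(m),\qquad A_a=o(m),\qquad Q-q=o(m).
\end{equation}
In particular $h_\infty=z^a\psi_a$. For this tensor $\Delta_Lh_\infty=0$ and $\beta(h_\infty)$ is parallel, so $D\Ric_{g_\gamma}(h_\infty)=0$. Then \eqref{e:first} gives $\Ric_{\gamma_0}=o(m)$. Put $\hat\gamma_z=\mathcal{N}(\gamma_z)$, so that $\vp(z)=[\hat\gamma_z]$. By Lemma \ref{l:retract} and \eqref{e:exp},
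\begin{equation}\label{e:exp2}
\hat\gamma_z=\hat\gamma_0+mz^a\psi_a+o(m),\qquad\gamma_z-\hat\gamma_z=o(m).
\end{equation}

At $z=0$ write $\de_a\hat\gamma=\kappa_a+\Lie_{Z_a}\hat\gamma_0$ with $\kappa_a\in K_{\hat\gamma_0}$. The divergence of $\de_a\hat\gamma$ is $o(m)$ by \eqref{e:exp2}, so $Z_a=o(m)$. Pull back by the time-one flow of the vertical field $-z^aZ_a$. This changes $g$ by $o(m)$ and preserves the leaves, $q$, $\vp$, \eqref{e:exp} and \eqref{e:exp2}. We no longer need the condition $z^aA_a=0$. So we may assume that
\begin{equation}\label{e:horiz}
\de_a\hat\gamma\in K_{\hat\gamma_0}\quad\text{at }z=0.
\end{equation}

\noindent\emph{Claim 4.} Let $\hat g=q+\hat\gamma_z$ and $\mathcal{E}=\Ric_{\hat g}-\lambda\hat g$. Then at $z=0$,
\[
\Pi_{\hat\gamma_0}\mathcal{E}^{VV}=o(m^2),\qquad\fint_Y\mathcal{E}^{HH}\,dv_{\hat\gamma_0}=o(m^2).
\]

\noindent\emph{Proof of Claim 4.} Put $u=g-\hat g$ and $\hat p=q+\hat\gamma_0$. Then $u=o(m)$ and $\hat g-\hat p=O(m)$. Expanding $\Ric_g=\lambda g$ about $\hat g$, we get
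\[
\mathcal{E}=-D\Ric_{\hat g}(u)+o(m^2)=-D\Ric_{\hat p}(u)+o(m^2).
\]
By \eqref{e:avg}, and since $\hat\gamma_0\in K_{\hat\gamma_0}$, it suffices to show that $\Pi_{\hat\gamma_0}u^{VV}$ and the $\hat\gamma_0$-average of $u^{HH}$ are $o(m^2)$ as $C^2$ functions of $z$.

We have $u^{VV}=\gamma_z-\hat\gamma_z$. By \eqref{e:orth},
\[
\Pi_{\hat\gamma_0}u^{VV}=(\Pi_{\hat\gamma_0}-\Pi_{\hat\gamma_z})u^{VV}=O(m)\,o(m).
\]
We also have $u_{ab}=Q_{ab}-q_{ab}+\gamma_z(A_a,A_b)$. The last term is $o(m^2)$. The function $Q_{ab}-q_{ab}$ is $o(m)$ and has $\gamma_z$-average zero. Since $\gamma_z-\hat\gamma_0=O(m)$, its $\hat\gamma_0$-average is $o(m^2)$.\hfill$\Box$\medskip

We can now conclude. By \eqref{e:horiz}, at $z=0$ the function $\de_a\log\sqrt{\det\hat\gamma}=\frac12\tr\de_a\hat\gamma$ is constant on $Y$. So it equals $\de_a\log V$, and the fiber average of $\nabla^2\log\sqrt{\det\hat\gamma}$ equals $\nabla^2\log V$. Likewise $\frac14\fint\langle\de_a\hat\gamma,\de_b\hat\gamma\rangle=(\vp^*G)_{ab}$ there. By \eqref{e:hh}, the average of $\mathcal{E}^{HH}$ is the left-hand side of \eqref{e:base}. By \eqref{e:vv} and Lemma \ref{l:conn}, $-2\Pi_{\hat\gamma_0}\mathcal{E}^{VV}$ is the left-hand side of \eqref{e:map}. So Claim 4 proves (4).

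On the central leaf, $\tau_{\hat g}(\vp)=\tau_q(\vp)+d\vp(\nabla\log V)$. The first two derivatives of $\vp$ are $O(m)$ and $g-\hat g=o(m)$, so $\tau_g(\vp)-\tau_{\hat g}(\vp)=o(m^2)$. This proves (2).

Let $G_{ab}=G(\psi_a,\psi_b)$. By \eqref{e:exp2}, $d\vp(\de_a)=m\psi_a+o(m)$, so $|d\vp|^2=m^2\sum_aG_{aa}+o(m^2)$. The $L^2$ and $C^0$ norms on $K_\gamma$ are equivalent, uniformly for $\gamma\in\cK$. Together with Claim 3 and $|T|\leq1$, this gives (1). Finally,
\[
m^{-4}\fint|d\vp\circ\II|^2\longrightarrow\sum_{a,b}G_{ab}\cdot\frac14\fint\langle\psi_a,\psi_b\rangle=\sum_{a,b}G_{ab}^2\geq\frac1k\Big(\sum_aG_{aa}\Big)^2,
\]
which is (3).
\end{proof}

\section{The interior estimate}\label{s:estimate}

In this section we prove Theorem \ref{t:main}. In case (a) it is enough to treat $\cK=\{\gamma_*\}$. Indeed, if $\ve_*$ works for $\{\gamma_*\}$, we choose the neighborhood in (a), and then $\ve$, so small that every $\ve$-neck modeled on $\cK$ restricts to an $\ve_*$-neck modeled on $\gamma_*$.

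\subsection{The blowup sequence}\label{s:blowup}

Suppose that the theorem fails. Then there are Einstein manifolds $(M_i,g_i)$ and balls $B(p_i,2\rho_i)$ consisting of $\ve_i$-neck points, with $\ve_i\to0$, such that
\[
\sup_{B(p_i,\rho_i)}|\nabla P_i|\geq i\big(\rho_i^{-1}+|\lambda_i|^{1/2}\big).
\]
Let $x_i$ maximize $(\frac32\rho_i-d(p_i,x))|\nabla P_i|(x)$ on $B(p_i,\frac32\rho_i)$. Put $D_i=\frac32\rho_i-d(p_i,x_i)$ and $\mu_i=|\nabla P_i|(x_i)$. Then $\mu_iD_i\geq i/2$ and $\mu_i\geq\frac i3|\lambda_i|^{1/2}$, and $|\nabla P_i|\leq2\mu_i$ on $B(x_i,D_i/2)$. Rescale so that $\mu_i=1$. Then
\begin{equation}\label{e:picked}
\lambda_i\to0,\qquad D_i\to\infty,\qquad|\nabla P_i|(x_i)=1,\qquad|\nabla P_i|\leq2\ \text{ on }B(x_i,D_i/2).
\end{equation}

Fix $R$. If $x\in B(x_i,R)$ has scale $r$, then either $r\leq4\ve_iR$, or \eqref{e:crude} applies at $x_i$ and gives $r\leq C\ve_i$. So the scales tend to zero uniformly on $B(x_i,R)$. Hence Proposition \ref{p:key} applies, with $m_i=3$, to every sequence of points of $B(x_i,R)$, and its conclusions hold uniformly on this ball. Drop the index $i$ and put $e=|d\vp|^2$. For large $i$,
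\begin{equation}\label{e:energy}
e(x_i)\geq c>0,\qquad e\leq C\ \text{ and }\ |\tau(\vp)|=o(1)\ \text{ on }B(x_i,R).
\end{equation}
Here $c$ and $C$ do not depend on $R$. In the rest of this section, $o(1)$ refers to uniform convergence as $i\to\infty$ on each fixed ball $B(x_i,R)$.

\subsection{The Bochner inequality}

By \cite[Thm 6.33]{CC1}, for large $i$ there is a cutoff function $\chi$, equal to $1$ on $B(x_i,R)$ and supported in $B(x_i,2R)$, with $0\leq\chi\leq1$ and $R|\nabla\chi|+R^2|\Delta\chi|\leq C(n)$.\medskip

\noindent\emph{Claim.} There are vector fields $Z=o(1)$ and uniformly bounded functions $E\geq0$ such that, for every $R$, we have $\fint_{B(x_i,R)}E\to0$ and
\begin{equation}\label{e:bochner}
\tfrac12\Delta e\geq\tfrac1ke^2+\dv Z-E\quad\text{on }B(x_i,R).
\end{equation}

\noindent\emph{Proof of the Claim.} The Bochner formula for $\vp:M\to\cM$ reads
\[
\tfrac12\Delta e=|\nabla d\vp|^2+\dv\langle\tau(\vp),d\vp\rangle-|\tau(\vp)|^2+\lambda e-\Theta.
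\]
Here $\Theta=\sum_{j,l}\sec_G(d\vp(e_j),d\vp(e_l))\,|d\vp(e_j)\wedge d\vp(e_l)|^2$ for an orthonormal frame $\{e_j\}$ of $M$. By \eqref{e:picked} and \eqref{e:energy}, the quantities $\langle\tau(\vp),d\vp\rangle$, $|\tau(\vp)|^2$ and $\lambda e$ are $o(1)$.

Since $\vp$ is constant on the leaves, $\nabla d\vp(v,w)=-d\vp(\II(v,w))$ for vertical $v,w$. Hence $|\nabla d\vp|^2\geq f:=|d\vp\circ\II|^2$. The function $f$ is bounded, and by Proposition \ref{p:key}(3) its leafwise average satisfies $\bar f\geq e^2/k-o(1)$. On each leaf solve the Poisson equation with right-hand side $f-\bar f$, and let $Z'$ be the leafwise gradient of the solution. This is a smooth vertical vector field on $M$. Elliptic estimates on the universal cover of the leaf give $|Z'|\leq Cr=o(1)$. Moreover,
\[
\dv Z'=f-\bar f+O(|S||Z'|)=f-\bar f+o(1).
\]
So \eqref{e:bochner} holds with $Z=Z'+\langle\tau(\vp),d\vp\rangle$ and $E=\max\{\Theta,0\}+o(1)$.

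In case (b) we have $\Theta\leq0$, and the claim follows. In case (a), let $\vp_1$ be the component of $\vp$ in $\cM_1$. It converges uniformly to $[\gamma_*]$. Since $\cM=\R\times\cM_1$, we have $\Theta\leq C|d\vp_1|^4\leq C|d\vp_1|^2$. Let $u$ be the squared distance from $\vp_1$ to $\gamma_*$, computed in the chart at $\gamma_*$. This is a smooth function which does not depend on the lift. It satisfies $u=o(1)$ and $\Delta u\geq|d\vp_1|^2-o(1)$. Integrating against $\chi$ and using volume doubling gives $\fint_{B(x_i,R)}|d\vp_1|^2\to0$.\hfill$\Box$

\subsection{The contradiction}

Integrate \eqref{e:bochner} against $\chi$. By volume doubling and \eqref{e:energy},
\[
\limsup_{i\to\infty}\fint_{B(x_i,R)}e^2\leq CR^{-2},
\]
with $C$ independent of $R$. For large $i$ we have $\Ric\geq-R^{-2}$. So $B(x_i,R)$ satisfies a scale-invariant Sobolev inequality for the normalized measure, with a constant depending only on $n$ \cite[Thm 3.1]{SC}. Moser iteration for the inequality $\frac12\Delta e\geq\dv Z-E$ then gives
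\[
e(x_i)\leq C(n)\bigg[\Big(\fint_{B(x_i,R)}e^2\Big)^{1/2}+R\sup_{B(x_i,R)}|Z|+R^2\Big(\fint_{B(x_i,R)}E^n\Big)^{1/n}\bigg].
\]
The last two terms tend to zero as $i\to\infty$. Hence $\limsup e(x_i)\leq C/R$ for every $R$, which contradicts \eqref{e:energy}. This proves Theorem \ref{t:main}.\hfill$\Box$

\section{Collapsed limits}\label{s:limits}

We recall the theory of a sequence of $k$-dimensional Riemannian balls with compact closure and uniformly bounded Ricci curvature. If their volumes tend to zero, then the limit has Hausdorff dimension at most $k-1$ \cite{CC2}. If the volumes are bounded below, then the points of the limit with Euclidean tangent cones form an open set. Near such points the harmonic radius is bounded below, and the metrics subconverge in $C^{1,\alpha}$ and weakly in $W^{2,s}$ for all $s<\infty$ \cite{An1,Co,CC2}. The complement has Hausdorff dimension at most $k-4$, and is empty if $k\leq3$ \cite{CN}.

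Theorem \ref{t:limit} follows from the next proposition and from Theorem \ref{t:main}, applied with $\rho=1/4$ at the points of $B(p_i,3/2)$.

\begin{proposition}\label{p:limit}
The conclusions of Theorem \ref{t:limit} hold for any compact $\cK$, provided that $|\nabla P_i|$ is uniformly bounded on $B(p_i,3/2)$. In part {\rm(2)}, $\Sigma$ is the set of points with a non-Euclidean tangent cone. Away from $\Sigma$, a subsequence of $(q_i,\vp_i)$ converges to $(q,\vp)$ locally in $C^{1,\alpha}$, after $\vp_i$ is composed with a dilation.
\end{proposition}

\begin{proof}
Let $N_i$ be the space of leaves that meet $B(p_i,5/4)$. The necks are embedded, so the leaves are compact and have saturated product neighborhoods. Hence $N_i$ is a manifold and the projection is a $Y$-bundle. Let $q_i$ be the base metric. Since $\ve_i\to0$, the projection changes the lengths of horizontal vectors by a factor $1+o(1)$. The diameters of the fibers tend to zero. So small balls in $N_i$ have the same limits as the corresponding balls in $M_i$.

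Proposition \ref{p:key} applies uniformly over $N_i$, with $m_i$ a fixed constant. Thus $|d\vp_i|\leq C$, and \eqref{e:base}--\eqref{e:map} hold for $(q_i,\vp_i,\lambda_i)$ up to errors tending to zero uniformly. Compose $\vp_i$ with a dilation so that $V(\vp_i(p_i))=1$; this does not affect the equations. Then $v_i=\log V(\vp_i)$ is uniformly bounded and uniformly Lipschitz, and the maps $\vp_i$ take values in a fixed compact subset of $\cM$. Applying the parallel form $d\log V$ to \eqref{e:map} gives
\begin{equation}\label{e:vol}
\Delta_{q_i}v_i+|\nabla v_i|^2=-d\lambda_i+o(1).
\end{equation}

For $k\geq3$ put $w_i=v_i/(k-2)$ and $\tilde q_i=e^{2w_i}q_i$. By \eqref{e:base} and the formula for a conformal change,
\begin{equation}\label{e:conf}
\Ric_{\tilde q_i}=\vp_i^*G+\lambda_iq_i+\frac{dv_i\otimes dv_i-(\Delta_{q_i}v_i+|\nabla v_i|^2)q_i}{k-2}+o(1).
\end{equation}
The Hessian of $v_i$ has canceled, and the right-hand side is bounded by \eqref{e:vol}. For $k\leq2$ put $w_i=0$ and $\tilde q_i=q_i$. If $k=2$, then \eqref{e:vol} and the trace of \eqref{e:base} bound the Gauss curvature. This proves (1).

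In (2) we may assume that $w_i$ converges uniformly. Locally, the limit of $(N_i,\tilde q_i)$ is then $X$ with its length metric multiplied by a positive continuous function. This changes neither Hausdorff dimensions nor, up to scale, tangent cones. Since $B(p,1)$ has dimension $k$, some small ball is noncollapsed, and then all are by volume comparison. So the results recalled above apply to $\tilde q_i$ and give the assertions about $\Sigma$.

Near a point outside $\Sigma$, use harmonic coordinates for $\tilde q_i$. The maps $\vp_i$ have bounded gradient and bounded tension field, so they are bounded in $W^{2,s}$ for all $s<\infty$. The same then holds for $w_i$ and $q_i$. A subsequence converges in $C^{1,\alpha}$ and weakly in $W^{2,s}$, and the limit satisfies \eqref{e:base}--\eqref{e:map} almost everywhere. In the limit, both $\Ric_{\tilde q}$ and $\tau_{\tilde q}(\vp)$ are smooth functions of $\tilde q$, $\vp$ and $d\vp$. This follows from \eqref{e:map}, \eqref{e:vol} and \eqref{e:conf}, with the trace of \eqref{e:base} in place of \eqref{e:conf} if $k=2$. In harmonic coordinates this is an elliptic system, so $\tilde q$ and $\vp$ are smooth by Schauder estimates. Hence $q$ is smooth as well.
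\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reif}]
Suppose that the theorem fails. Section \ref{s:blowup} did not use admissibility, so we again obtain a rescaled sequence satisfying \eqref{e:picked} and \eqref{e:energy}. By \eqref{e:crude}, the scale at $x_i$ is at most $C\ve_i$, while $\rho_i\to\infty$. So the extra hypothesis implies that $(M_i,x_i)$ converges to $\R^k$. Apply Proposition \ref{p:limit} on larger and larger balls. We obtain a solution of \eqref{e:base}--\eqref{e:map} on all of flat $\R^k$, with $\lambda=0$. By \eqref{e:energy} and $C^1$ convergence, $d\vp(0)\neq0$. But \eqref{e:vol} says that $V(\vp)$ is a positive harmonic function, hence constant. Then \eqref{e:base} gives $\vp^*G=0$, a contradiction.
\end{proof}

\section{The case of complete manifolds}\label{s:complete}

\begin{proof}[Proof of Corollary \ref{c:split}]
Letting $\rho\to\infty$ in Theorem \ref{t:main} gives $|\nabla P|\leq C|\lambda|^{1/2}$ on $M$.

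Suppose that there are examples $M_i$ with $\ve_i\to0$ and $\lambda_i\neq0$. Put $m_i=(C+1)|\lambda_i|^{1/2}$. By \eqref{e:crude}, $m_ir\to0$ uniformly on $M_i$, so Proposition \ref{p:key} applies to every sequence of points. Apply $d\log V$ to part (2). Then $v_i=\log V(\vp_i)$ satisfies
\[
\Delta_{g_i}v_i=-d\lambda_i(1+o(1))\quad\text{uniformly on }M_i.
\]
Fix a large $i$. If $\lambda_i>0$, then $M_i$ is compact by Myers' theorem, and we get a contradiction at a minimum of $v_i$. If $\lambda_i<0$, then $\Delta v_i$ has a positive lower bound. On the other hand $v_i$ is bounded above, since $V(\vp_i)\leq2r^d$ and $r^2|\lambda_i|\leq1$. This contradicts the Omori-Yau maximum principle.

Thus $\lambda=0$ if $\ve$ is small enough, and then $\nabla P=0$. By de Rham's theorem, the universal cover of $M$ is the product of a $k$-manifold and the universal cover of a leaf, which is $Y$.
\end{proof}

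\end{document}
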